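\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ol}{\overline}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\dn}{dn}

\numberwithin{equation}{section}

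\begin{document}

\title[Non-Isolated Band Edges]{Non-Isolated Band Edges and Accumulation of Defect Eigenvalues
for Periodic Elliptic Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\ge4$ we construct a uniformly elliptic operator $-\dv(g\nabla)$ with real,
smooth, periodic coefficients for which an edge of a spectral gap is attained precisely on a
two-dimensional torus of quasimomenta. Hence the theorem of Filonov and Kachkovskiy on isolated
band edges, and with it the Liouville property at the boundary of the spectrum, does not extend
from the plane to these dimensions.

For $d=4$ every compactly supported potential well, however shallow, creates infinitely many
eigenvalues in the gap. Thus Rofe-Beketov's finiteness theorem fails for this operator as well.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the structure of the edges of spectral gaps for operators
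\be\label{eq:H}
H=-\dv(g\nabla)+V \quad\text{in}\quad L^2(\R^d).
\ee
We assume throughout that the coefficients are real, smooth, and periodic, and that the matrix $g$
is symmetric and positive definite. Given an endpoint $E$ of a gap, we want to know at how many
quasimomenta it is attained, and whether a localized perturbation can make eigenvalues
accumulate at $E$.

For $d=1$ the answers are classical. Each edge is attained at one quasimomentum and the band function
is nondegenerate there \cite{ea}. Rofe-Beketov \cite{rb} proved that a perturbation of a Hill operator
with finite first moment produces only finitely many eigenvalues in each gap.

For $d\ge2$ the lowest edge is still attained at a single nondegenerate point (see Kirsch and Simon
\cite{ks}). At the other edges, results on gap eigenvalues such as those of Raikov \cite{ra} and of
Hundertmark and Simon \cite{hs} take finitely many nondegenerate extrema as a hypothesis.
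Zelenko \cite{ze} studied the alternative. He showed that a simple edge of Morse--Bott type,
attained on a manifold of positive dimension and of codimension at most two, would give birth to
infinitely many eigenvalues under arbitrarily weak defects. Furthermore, by a theorem of Kuchment and
Pinchover \cite{kp}, the solutions of $Hu=Eu$ of a given polynomial growth form a finite-dimensional
space if and only if $E$ is attained at finitely many quasimomenta.

Filonov and Kachkovskiy \cite{fk} proved this finiteness for all operators \eqref{eq:H} in the plane,
and left higher dimensions open. For $-\Delta+V$ with \emph{generic} $V$, the edges are simple by
Klopp and Ralston \cite{kr}, and Tao and Yang \cite{ty} recently showed that they are also isolated and
nondegenerate in every dimension $d\ge 2$. We refer to \cite{ku} for further background.

The known examples of non-isolated edges lie outside the class \eqref{eq:H}. They occur for discrete
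operators \cite[Sect.~7]{fk} and for quantum graphs \cite{bk}. They are also easy to obtain from a
magnetic field (Remark~\ref{rem:main} below). Similarly, constant band functions occur for coefficients
which are merely H\"older continuous \cite{fi} and on certain covering manifolds \cite{kos}.

This leaves two questions for \eqref{eq:H}. Is every gap edge attained at finitely many quasimomenta?
Does a compactly supported defect produce only finitely many eigenvalues in a gap? We will answer the
first one negatively for all $d\ge4$ and the second one negatively for $d=4$.

Write $\R^4=\C_z\times\R^2_y$. We start from a periodic operator in $y$ having three periodic solutions
at a band edge and let $\chi(z,y)$ be a linear combination of them with $z$-dependent coefficients.
Then we solve for a real operator which annihilates
\be\label{eq:family}
\chi(z,y)F(z)\qquad\text{for every entire function } F.
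\ee
Averaging over $y$ produces a pair of Pauli operators with opposite magnetic fields, and
\eqref{eq:family} is the space of zero modes of Aharonov and Casher \cite{ac} and of Dubrovin and Novikov
\cite{dn}. The idea of obtaining Landau levels from extra variables of a real operator underlies the
examples of Kobayashi, Ono, and Sunada \cite{kos}, where the extra variable is a compact fibre. In our
case $y$ ranges over the whole plane. The main task is to keep \eqref{eq:family} exact while leaving
a spectral gap next to it.

\section{Main results}\label{sec:res}

For an operator \eqref{eq:H} which is periodic with respect to $\Z^d$, let
$F_E\subseteq\R^d/(2\pi\Z)^d$ be the real Fermi set. It consists of those $k$ for which $Hu=Eu$ has a
nontrivial Bloch solution, that is, a solution with $e^{-ik\cdot x}u(x)$ periodic.
The proofs of the following theorems are given in Section~\ref{sec:con}.

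\begin{theorem}\label{thm:main}
Let $d\ge4$. There are a real, symmetric, positive definite, $\Z^d$-periodic matrix
$g\in C^\infty(\R^d)$ and numbers $0<\delta<E$ such that $H=-\dv(g\nabla)$ satisfies
\be
\spec(H)\cap(E-\delta,E)=\emptyset,\qquad F_E=\{k\,|\,k_3=\dots=k_d=0\}.
\ee
Moreover, $Hu=Eu$ has a nontrivial solution which is periodic in $x_3,\dots,x_d$ and is
$O(e^{-c(x_1^2+x_2^2)})$ for some $c>0$.
\end{theorem}

\noindent
Since $F_E$ has measure zero, $E$ is not an eigenvalue of $H$. It is the lower endpoint of a band of
positive length. Since Bloch solutions with different quasimomenta are linearly independent, we also get

\begin{corollary}
At the gap edge $E$ the bounded solutions of $Hu=Eu$ form a space of infinite dimension.
\end{corollary}

Next we turn to perturbations. For $d=4$ the set $F_E$ has codimension two, and no condition on the size
or the decay of a potential well can prevent accumulation.

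\begin{theorem}\label{thm:def}
Let $d=4$ and let $H$, $E$ be as in Theorem~\ref{thm:main}. Suppose $W\ge0$ is continuous, compactly
supported, and not identically zero. Then $H-W$ has infinitely many eigenvalues in $(E-\delta,E)$
accumulating at $E$.
\end{theorem}

\begin{remark}\label{rem:main}
(i). The matrix $g$ is anisotropic and the construction uses four variables. We obtain no
counterexample for $d=3$, and none for $-\Delta+V$.

(ii). Reality of the coefficients is the main constraint. Consider instead $(-i\nabla-a\,e(x_3))^2$ in
$\R^3$ with $e=(\cos x_3,\sin x_3,0)$, which is familiar from liquid crystals \cite{pa}. After Fourier
transform in $x_1,x_2$, the bottom of the spectrum depends only on the modulus of the dual variable $\xi$.
It equals $a^2$ at $\xi=0$ and is $O(a)$ for $|\xi|=a$, so for large $a$ it is minimal on a circle.
For \eqref{eq:H} this cannot happen at the lowest edge, and an interior gap has to be used.
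\end{remark}

\section{Spectral gaps in brief}\label{sec:gap}

Here we fix notation and recall two tools. Scalar products are antilinear in the first argument.
We write $L[u,v]$ for the form of an operator $L$ and abbreviate $L[u]=L[u,u]$. By Floquet theory
\cite{ku}, an operator $L$ which is periodic in some variables $y$ is the direct integral of the operators
$L(k)=e^{-ik\cdot y}Le^{ik\cdot y}$ acting on functions periodic in $y$. Here $k$ runs through the
Brillouin zone, which we center at $0$.

Gaps will be detected as follows.

\begin{lemma}\label{lem:gap}
Let $L$ be self-adjoint and bounded from below. Let $\cN$ be a closed subspace whose orthogonal
projection preserves the form domain. If $L[u]\le\lam_-\|u\|^2$ on $\cN$ and $L[u]\ge\lam_+\|u\|^2$ on
$\cN^\perp$, then $\spec(L)\cap(\lam_-,\lam_+)=\emptyset$.
\end{lemma}

\begin{proof}
Split $u$ in the domain of $L$ as $u=u_-+u_+\in\cN\oplus\cN^\perp$. For $\lam\in(\lam_-,\lam_+)$,
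$$
\re\langle u_+-u_-,(L-\lam)u\rangle=(L-\lam)[u_+]-(L-\lam)[u_-]\ge\min_\pm|\lam-\lam_\pm|\,\|u\|^2 .
$$
Since $\|u_+-u_-\|=\|u\|$, we get $\|(L-\lam)u\|\ge\min_\pm|\lam-\lam_\pm|\,\|u\|$.
\end{proof}

The second tool is the Birman--Schwinger principle. Let $W\ge0$ be bounded with compact support.
Then $H-W$ has the same essential spectrum as $H$. For $\lam$ in a gap of $H$ the operator
\be\label{eq:BS}
T(\lam)=W^{1/2}(H-\lam)^{-1}W^{1/2}
\ee
is compact, self-adjoint, norm continuous, and nondecreasing in $\lam$, and
$$
\dim\ker(H-W-\lam)=\dim\ker(T(\lam)-1).
$$
Consequently, eigenvalues of $H-W$ accumulate at the upper end $E$ of the gap as soon as the number of
eigenvalues of $T(\lam)$ above $1$ is unbounded as $\lam\uparrow E$.

\section{Exact solutions at a band edge}\label{sec:con}

Points of $\R^4$ are now written as $(x,y)\in\R^2\times\R^2$, and we set $z=x_1+ix_2$,
$\partial=\partial_z$, $\db=\partial_{\bar z}$. Until the four-dimensional operator has been constructed,
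$\nabla$ and $\dv$ refer to $y$. For a function $f(y)$ put $Jf=(f,\partial_{y_1}f,\partial_{y_2}f)$.

Let $A=-\Delta_y+U(y)$, where $U$ is real-valued, real analytic, and periodic. Denote the torus of periods
by $\T$, and let $\cE$ be the space of real periodic solutions of $Af=0$.

\begin{definition}\label{def:ample}
We call $0$ an ample edge of $A$ if the following conditions hold.
\begin{enumerate}
\item[(i)] $\dim\cE=3$, and $\spec(A(k))\cap(-\gamma,\gamma|k|^2)=\emptyset$ for some $\gamma>0$ and all
$k$ in the Brillouin zone.
\item[(ii)] The Wronskian matrix $(Jf_1,Jf_2,Jf_3)$ of a basis of $\cE$ has rank at least two everywhere
and rank three somewhere.
\item[(iii)] No $f\in\cE\setminus\{0\}$ vanishes at a point together with its first and second derivatives.
\item[(iv)] Any two linearly independent elements of $\cE$ have finitely many common zeros in $\T$.
\end{enumerate}
\end{definition}

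\noindent
Such an operator is exhibited in Lemma~\ref{lem:lame}. We fix it, together with an orthonormal basis
$f_1,f_2,f_3$ of $\cE$.

Let $\sigma$ and $\wp$ be the Weierstrass functions of the lattice $\Z+i\Z$. Recall that
\be\label{eq:sigma}
\sigma(z+\omega)=-\sigma(z)e^{\pi\bar\omega(z+\omega/2)},\qquad \omega\in\{1,i\}.
\ee
The vector
$$
\Theta=\sigma^4\,\big(1-\wp^2,\;i(1+\wp^2),\;2\wp\big)
$$
is entire, has no zeros, and satisfies $\sum_l\Theta_l^2=0$. Define the real analytic function
\be\label{eq:chi}
\chi(z,y)=|\Theta(z)|^{-2}\sum_{l=1}^3\ol{\Theta_l(z)}\,f_l(y).
\ee
Then
\be\label{eq:null}
A\chi=0,\qquad\int_\T\chi^2\,dy=0,\qquad\int_\T|\chi|^2\,dy=|\Theta|^{-2}.
\ee
In particular, $\re\chi$ and $\im\chi$ are orthogonal nonzero elements of $\cE$ for every $z$.
The product $\chi\sigma^4$ is periodic in $z$. Hence a translation by a period multiplies $\chi$ by a
zero-free entire function of $z$. Since $|\Theta|e^{-2\pi|z|^2}$ is periodic by \eqref{eq:sigma}, we
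also have
\be\label{eq:gauss}
\chi(z,y)=O(e^{-2\pi|z|^2}).
\ee

By a \emph{fibre operator} we mean a differential operator in $y$ whose coefficients are smooth and
periodic in $(x,y)$. For a smooth periodic $\C^2$-valued function $\kappa(x,y)$ set
\be\label{eq:D}
D=\db+2\kappa\cdot\nabla+\dv\kappa=\tfrac12(D_1+iD_2),
\ee
where $D_1$, $D_2$ are real. Both are skew-symmetric, $D^*=-\frac12(D_1-iD_2)$, and $D_l-\partial_{x_l}$
is a fibre operator. The commutator $[D_1,D_2]$ is a real skew-symmetric fibre operator of first order.
Therefore it equals $2\theta\cdot\nabla+\dv\theta$ for a real vector field $\theta$.

\begin{lemma}\label{lem:DS}
There are $\kappa$ and a real symmetric fibre operator $S$ of second order such that, with
$R=i[D_1,D_2]+S$,
\be\label{eq:ann}
D\chi=0,\qquad R\chi=0,
\ee
and, for all $z$ and $a=1,2$,
\be\label{eq:flux}
\int_\T\chi^2\kappa_a\,dy=0,\qquad\int_\T\bar\chi\,[R,y_a]\chi\,dy=0 .
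\ee
\end{lemma}

\begin{proof}
The conditions on $\kappa$ are affine, involve no $x$-derivatives of $\kappa$, and do not change if $\chi$
is multiplied by a zero-free holomorphic function of $z$. By a partition of unity on $\R^2/\Z^2$ it
suffices to satisfy them locally in $z$. This is done by Lemma~\ref{lem:kappa} with $\phi=-\db\chi$,
which applies since $\int_\T\chi\,\db\chi\,dy=0$ by \eqref{eq:null}.

Once $\kappa$ is fixed, the same reduction applies to $S=-\dv(G\nabla)+V$. Let $j=\im(\bar\chi\nabla\chi)$.
Integration by parts gives
$$
\int_\T\bar\chi\,[R,y_a]\chi\,dy=2i\int_\T\big(\theta|\chi|^2-Gj\big)_a\,dy .
$$
Now use Lemma~\ref{lem:S} with $\phi=-i[D_1,D_2]\chi$ and $q=\int_\T\theta|\chi|^2dy$. Note that
$\int_\T\bar\chi\phi\,dy$ is real because $i[D_1,D_2]$ is a symmetric fibre operator.
\end{proof}

We introduce the real symmetric differential expression
\be\label{eq:B}
B=-D_1^2-D_2^2+S=4D^*D+R .
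\ee
By \eqref{eq:ann}, every smooth function $F(z)$ satisfies
\be\label{eq:BF}
D(\chi F)=\chi\,\db F,\qquad B(\chi F)=4D^*(\chi\,\db F).
\ee
Thus both $A$ and $B$ annihilate the family \eqref{eq:family}. The role of \eqref{eq:flux} is to make
the flux of these solutions in the $y$-directions vanish.

Next we estimate $B$ on functions with values in $\cE$. Norms are taken on $\R^2\times\T$, and $\Pi$
denotes the orthogonal projection onto $\C\otimes\cE$ in the variable $y$.

\begin{lemma}\label{lem:eff}
The operator $S$ can be chosen such that $B[v]\ge0$ for all $v=\Pi v\in H^1$ and such that, with
$N=B[v]^{1/2}$,
\begin{gather}
\|v\|_{H^1}\le C(N+\|v\|),\label{eq:e1}\\
|B[u,v]|\le CN\|u\|_{H^1}\quad(u\in H^1),\qquad\|(1-\Pi)Bv\|\le CN,\label{eq:e2}\\
|\langle v,[B,y_a]v\rangle|\le CN\|v\|_{H^1},\qquad a=1,2.\label{eq:e3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\nu(z,\cdot)$ be the unit vector which completes $\re\chi$, $\im\chi$ to a positively oriented
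orthogonal basis of $\cE$. It is smooth and periodic in $z$. The real first order fibre operator
$$
Xf=|\Theta|^2\det(J\re\chi,\,J\im\chi,\,Jf)
$$
satisfies $X\chi=0$. By (ii) and periodicity, $\int_\T|X\nu|^2dy\ge c>0$. We replace $S$ by $S+MX^*X$ with
a large constant $M$. This preserves \eqref{eq:ann} and \eqref{eq:flux}.

The functions $\chi,\bar\chi,\nu$ form an orthogonal basis of $\C\otimes\cE$. By density it suffices to
consider
$$
v=\chi F_1+\ol{\chi F_2}+\nu F_3,\qquad F_l\in C_0^\infty(\R^2).
$$
Each summand arises from $v$ by a smooth periodic projection, so its $H^1$ norm is at most $C\|v\|_{H^1}$.
By \eqref{eq:BF} and reality of $B$, the first two diagonal terms of $B[v]$ are $4\|\chi\,\db F_1\|^2$
and $4\|\chi\,\db F_2\|^2$. The mixed term between them is $4\int\chi F_2\,D^*(\chi\,\db F_1)$. It vanishes,
since $\int_\T\chi^2dy=0$ and $\int_\T\chi D^*\chi\,dy=-\frac12\partial\int_\T\chi^2dy=0$. Since
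$\nu\perp\chi$,
$$
|B[\nu F_3,\chi F_1]|=4|\langle F_3\,D\nu,\chi\,\db F_1\rangle|\le C\|F_3\|\,\|\chi\,\db F_1\|,
$$
and likewise for $F_2$. Finally,
$B[\nu F_3]\ge\frac12\|\nabla_xF_3\|^2+(cM-C)\|F_3\|^2$. These constants do not depend on $M$.
Hence we can fix $M$ such that
\be\label{eq:coer}
B[v]\ge c\big(\|\chi\,\db F_1\|^2+\|\chi\,\db F_2\|^2+\|F_3\|_{H^1}^2\big).
\ee

Estimate \eqref{eq:e1} follows from $B[v]=\|D_1v\|^2+\|D_2v\|^2+S[v]$, because fibre operators are bounded
on $\Ran\Pi$. Next, \eqref{eq:BF} gives
$$
B[u,\chi F_1]=4\langle Du,\chi\,\db F_1\rangle,\qquad
(1-\Pi)B(\chi F_1)=4(\db F_1)(1-\Pi)D^*\chi .
$$
The function $(1-\Pi)D^*\chi$ is obtained from $\chi$ by a fibre operator and the projection, since
$\partial\chi\in\C\otimes\cE$. So its norm in $L^2(\T)$ is at most $C|\Theta|^{-1}$. Moreover,
$\|B(\nu F_3)+\nu\Delta_xF_3\|\le C\|F_3\|_{H^1}$. Together with \eqref{eq:coer} this proves \eqref{eq:e2}.

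For \eqref{eq:e3} we use that
$$
[B,y_a]=-8\bar\kappa_aD+8D^*\kappa_a+[R,y_a]
$$
is a real skew-symmetric operator of first order. All terms containing $F_3$ are therefore bounded by
$C\|F_3\|\,\|v\|_{H^1}$. By the second identity in \eqref{eq:flux}, the diagonal term of $F_1$ is
$$
-8\langle\chi F_1,\bar\kappa_a\chi\,\db F_1\rangle+8\langle\chi\,\db F_1,\kappa_a\chi F_1\rangle,
$$
which has the required bound. The same holds for $F_2$ by conjugation. By the first identity in
\eqref{eq:flux}, the mixed term contains no $\partial F_1$. It has the form
$$
\int\chi F_2\,[B,y_a](\chi F_1)=-8\int\bar\kappa_a\chi^2F_2\,\db F_1+\int\rho\,F_1F_2
$$
with some function $\rho$. The left-hand side is antisymmetric in $F_1,F_2$. Antisymmetrizing removes the
last integral, and what remains is bounded by $CN\|v\|$.
\end{proof}

The expression $B$ need not be elliptic. We repair this by adding a large multiple of $A$, which does not
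affect the solutions \eqref{eq:family}. A constant multiple would not do, since every negative band of
$A$ would give rise to a half-line of spectrum. So we let the factor oscillate in $x$. By
Lemma~\ref{lem:b} there are a smooth $\Z^2$-periodic function $b>0$ and $c>0$ such that
\be\label{eq:bgap}
\spec(-\Delta_x+\mu b)\cap(-c,c)=\emptyset\qquad\text{for}\quad-\gamma-\|U\|_\infty\le\mu\le-\gamma .
\ee
For $n\in\N$ set
\be\label{eq:L}
L=B+n^2b(nx)A .
\ee
Its principal symbol is $|\xi|^2+n^2b(nx)|\eta|^2+O(|\xi||\eta|+|\eta|^2)$, with an error independent of
$n$. For large $n$ it is therefore an operator of the form \eqref{eq:H} in $\R^4$. Let $L(k)$ be its
Floquet fibres with respect to $y$, acting in $L^2(\R^2\times\T)$.

\begin{lemma}\label{lem:L}
If $n$ is sufficiently large, there is $c>0$ such that
$\spec(L(k))\cap(-c,c|k|^2)=\emptyset$ for all $k$ in the Brillouin zone.
\end{lemma}

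\begin{proof}
The constants in this proof are independent of $n$ and $k$. Fix a small $k_0>0$. For $|k|\le k_0$ let
$\Pi(k)$ be the spectral projection of $A(k)$ for its three eigenvalues near $0$. It depends smoothly on
$k$ as a map into any Sobolev space on $\T$, and $\Pi(0)=\Pi$. For $|k|>k_0$ set $\Pi(k)=0$.

We first consider $v=\Pi(k)v\in H^1$ with $|k|\le k_0$. Write $v=\Pi(k)v_0=v_0+v_1$, where $v_0=\Pi v_0$
and $\|v_0\|\le2\|v\|$. Put $N=B[v_0]^{1/2}$ and $e=|k|\,\|v_0\|_{H^1}$. Then $\|v_1\|_{H^1}\le Ce$, and
$e\le C|k|(N+\|v\|)$ by \eqref{eq:e1}. The operator $B(k)$ differs from $B+i[B,k\cdot y]$ by a function of
size $O(|k|^2)$. Hence \eqref{eq:e2} and \eqref{eq:e3} give
$$
B(k)[v]\ge N^2-CNe-Ce^2\ge\tfrac12N^2-C|k|^2\|v\|^2,
$$
provided $k_0$ is small enough. By (i) we conclude
\be\label{eq:vv}
L(k)[v]\ge\tfrac12N^2+(cn^2-C)|k|^2\|v\|^2 .
\ee

Now split $L=L_0+Q$, where
$$
L_0=-\Delta_x+n^2b(nx)A,\qquad Q=B+\Delta_x,
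$$
and put $\|u\|_*^2=\|\nabla_xu\|^2+n^2(\|\nabla u\|^2+\|u\|^2)$. Since $Q$ has order at most one in $x$,
\be\label{eq:Q}
|Q(k)[u]|\le Cn^{-1}\|u\|_*^2 .
\ee
The operator $L_0(k)$ is the orthogonal sum of the operators $h_\mu=-\Delta_x+n^2\mu b(nx)$ over the
eigenvalues $\mu$ of $A(k)$. Those $\mu$ which do not belong to $\Pi(k)$ either lie in the range covered
by \eqref{eq:bgap} or satisfy $\mu\ge c$. In the first case $|h_\mu|\ge cn^2$ by scaling, and also
$|h_\mu|\ge h_\mu\ge-\Delta_x-Cn^2$. So in both cases $|h_\mu|\ge c(-\Delta_x+n^2(1+|\mu|))$, that is,
\be\label{eq:L0}
|L_0(k)|[u]\ge c\|u\|_*^2\qquad\text{if}\quad\Pi(k)u=0 .
\ee

Let $\cN$ be the negative spectral subspace of $L_0(k)$. It is orthogonal to $\Ran\Pi(k)$. For large $n$,
\eqref{eq:Q} and \eqref{eq:L0} show that $L(k)[u]\le-cn^2\|u\|^2$ on $\cN$. If $u\in\cN^\perp\cap H^1$,
write $u=v+r$ with $v=\Pi(k)u$. The same estimates give $L(k)[r]\ge cn^2\|r\|^2$. If $|k|>k_0$, then $u=r$.
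If $|k|\le k_0$, we use $L_0(k)[r,v]=0$ and $(1-\Pi)Qv_0=(1-\Pi)Bv_0$ together with \eqref{eq:e2} to get
$$
|L(k)[r,v]|\le\|r\|\,\|(1-\Pi(k))Q(k)\Pi(k)v_0\|\le C(N+e)\|r\|\le C(N+|k|\,\|v\|)\|r\| .
$$
For large $n$ this is absorbed by \eqref{eq:vv} and the bound for $L(k)[r]$. Therefore
$$
L(k)[u]\ge cn^2\big(|k|^2\|v\|^2+\|r\|^2\big)\ge c|k|^2\|u\|^2\quad\text{on }\cN^\perp,
$$
and Lemma~\ref{lem:gap} applies.
\end{proof}

We can now prove our theorems.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:L}, the operator $L$ has no spectrum in some interval $(-c,0)$, and every Bloch solution
of $Lu=0$ with real quasimomentum is periodic in $y$. By \eqref{eq:null} and \eqref{eq:BF},
$L(\chi F)=0$ for all entire $F$. Take
$$
F(z)=\sigma(z)^3\sigma(z-\alpha)e^{\pi\bar\alpha z},\qquad\alpha\in\C .
$$
By \eqref{eq:sigma}, the translation $z\mapsto z+\omega$ multiplies $\chi F$ by
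$e^{2\pi i\im(\bar\alpha\omega)}$. Thus every real quasimomentum in the $x$-directions occurs. The choice
$F=1$ gives the Gaussian solution \eqref{eq:gauss}.

If $d>4$, add to $L$ one copy of a Hill operator in each of the remaining variables. Choose it with lowest
edge $0$ and spectrum in $[0,\eps]\cup[\eps^{-1},\infty)$; a shifted Mathieu operator with large coupling
will do. For small $\eps$ the sum, again denoted by $L$, has no spectrum in $(-c/2,0)$. Its Bloch solutions
at energy $0$ are the previous ones multiplied by the periodic ground states of the Hill operators.
After a linear change of the variables $x_3,\dots,x_d$ the lattice is $\Z^d$.

It remains to remove the potential from $L=-\dv(g_0\nabla)+V_0$, where derivatives now refer to all
variables. Let $-E=\inf\spec(L)$ and let $\psi_0>0$ be the periodic solution of $L\psi_0=-E\psi_0$,
normalized such that $\psi_0^2$ has mean one. Division by $\psi_0$ turns $L+E$ into the operator
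with form $\int g_0\nabla u\cdot\nabla\bar u\,\psi_0^2\,dx$ in $L^2(\psi_0^2dx)$. By Moser's theorem
\cite{mo}, two smooth volume forms of equal total volume on a closed connected manifold differ by a
diffeomorphism isotopic to the identity. Hence there is a diffeomorphism $\Phi$ of $\R^d$ with
$\det\Phi'=\psi_0^2$ and $\Phi(x)-x$ periodic. In the coordinates $\Phi(x)$ we obtain
$$
H=-\dv(g\nabla),\qquad g=\big(\Phi'g_0(\Phi')^{\top}\big)\circ\Phi^{-1}.
$$
Both transformations are unitary and preserve quasimomenta and Gaussian bounds. Finally $E>0$, since
$F_0=\{0\}$ for an operator of this form.
\end{proof}

\noindent
For simple edges of Schr\"odinger operators the following argument is due to Zelenko \cite{ze}.
We include it since our edge is multiple.

\begin{proof}[Proof of Theorem~\ref{thm:def}]
Write $k=(k',k'')\in\R^2\times\R^2$ and let $H(k)$ be the Floquet fibres in all variables. The dimension
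of $\ker(H(k',0)-E)$ is constant near a point where it is minimal. Thus there are an open set $O$ and
$\eps>0$ such that, for $k'\in O$ and $|k''|<\eps$, the spectral projection $P(k)$ of $H(k)$ for the
eigenvalues near $E$ is smooth and $\Ran P(k',0)=\ker(H(k',0)-E)$. These eigenvalues are at least $E$.
The trace of $(H(k)-E)P(k)$ is therefore smooth and nonnegative, and it vanishes for $k''=0$.
So the eigenvalues are at most $E+C|k''|^2$.

Let $f\in L^2$ have compact support. Its Floquet transform $\hat f(k)$ is continuous, and for
$E-\delta/2<\lam<E$,
$$
\langle f,(H-\lam)^{-1}f\rangle\ge
\int_O\int_{|k''|<\eps}\frac{\|P(k)\hat f(k)\|^2}{C|k''|^2+E-\lam}\,dk''dk'-\frac2\delta\|f\|^2 .
$$
Since $|k''|^{-2}$ is not integrable in the plane, this tends to infinity as $\lam\uparrow E$ whenever
$\int\bar\psi f\ne0$ for some Bloch solution $\psi$ of $H\psi=E\psi$ with quasimomentum in $O\times\{0\}$.

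Take such solutions $\psi_1,\dots,\psi_m$ with distinct quasimomenta. By unique continuation the functions
$W^{1/2}\psi_l$ span a space of dimension $m$. For $\varphi\ne0$ in this space, $f=W^{1/2}\varphi$ is not
orthogonal to all $\psi_l$, and so $\langle\varphi,T(\lam)\varphi\rangle\to\infty$. By monotonicity and
compactness the divergence is uniform on the unit sphere. Hence $T(\lam)$ has at least $m$ eigenvalues
above $1$ for $\lam$ near $E$. As $m$ is arbitrary, the Birman--Schwinger principle finishes the proof.
\end{proof}

\section{Appendix: Solving for the coefficients}\label{sec:coef}

This section contains the two solvability results used in Lemma~\ref{lem:DS}. We fix $z_0$. All functions
depend smoothly on a parameter $z$ in a sufficiently small neighborhood of $z_0$. As before,
$j=\im(\bar\chi\nabla\chi)$.

\begin{lemma}\label{lem:sing}
The set $\Sigma=\{y\in\T\,|\,j(z_0,y)=0\}$ is finite. For $y_0\in\Sigma$ one can multiply $\chi$ by a
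constant of modulus one such that $\chi=u+iw$ satisfies one of the following at $(z_0,y_0)$:
\begin{enumerate}
\item[(a)] $\chi=0$ and $\nabla u$, $\nabla w$ are linearly independent;
\item[(b)] $Ju\ne0$, $Jw=0$, and the Hessian of $w$ has negative determinant.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $j=u\nabla w-w\nabla u$. If (a) fails at a zero of $j$, then $Ju$ and $Jw$ are linearly
dependent, and we can arrange $Jw=0$. Then $Ju\ne0$ by (ii). The Hessian of $w$ is nonzero by (iii) and
has trace zero since $Aw=0$. This gives (b). If moreover $\chi\ne0$ at the point, then it is an isolated
zero of $j=u^2\nabla(w/u)$. By (iv), all but finitely many points of the real analytic set $\Sigma$ are
therefore isolated. Hence $\Sigma$ contains no arc and is finite.
\end{proof}

\begin{lemma}\label{lem:div}
Let $h\in C^\infty(\T)$ have mean zero and vanish on finitely many disjoint small discs. Then $h=\dv Y$ for
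a smooth vector field $Y$ which has any prescribed integral and vanishes on the concentric discs of half
the radius. It depends smoothly on parameters and is real if the data are.
\end{lemma}

\begin{proof}
Start with $\nabla\Delta^{-1}h$ plus a constant vector. On each disc this field has no divergence, so it
equals $\nabla^\perp s$ for a function $s$ vanishing at the center. Subtract $\nabla^\perp(\zeta s)$, where
$\zeta$ is supported in the disc and equals one on the smaller disc. This changes neither the divergence
nor the integral.
\end{proof}

\begin{lemma}\label{lem:kappa}
Let $\phi(x,y)$ be real analytic with $\int_\T\chi\phi\,dy=0$. Then there is a smooth $\kappa$ with
$$
2\kappa\cdot\nabla\chi+\chi\dv\kappa=\phi,\qquad\int_\T\chi^2\kappa\,dy=0 .
$$
\end{lemma}

\begin{proof}
The equation is equivalent to $\dv(\chi^2\kappa)=\chi\phi$. At a zero of $\chi(z_0,\cdot)$ we have
$\nabla\chi\ne0$ by Lemma~\ref{lem:sing}, say $\partial_{y_1}\chi\ne0$. Extend $\chi$ and $\phi$
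holomorphically in $(x_1,x_2,y_1,y_2)$. Locally the zero set of $\chi$ is a graph $y_1=s(x,y_2)$, and
$$
\kappa_1=\chi^{-2}\int_{s(x,y_2)}^{y_1}\chi\phi\,dy_1,\qquad\kappa_2=0
$$
is a holomorphic solution, because the integral vanishes to second order on the graph.

Cut off these finitely many local solutions and call their sum $\kappa'$. The function
$h=\chi\phi-\dv(\chi^2\kappa')$ has mean zero and vanishes near the zeros of $\chi$. Take $Y$ from
Lemma~\ref{lem:div} with $\int Y=-\int\chi^2\kappa'$ and set $\kappa=\kappa'+\chi^{-2}Y$.
\end{proof}

\begin{lemma}\label{lem:S}
Let $\phi$ be smooth with $\int_\T\bar\chi\phi\,dy$ real, and let $q(z)\in\R^2$ be smooth. Then there are a
real symmetric matrix $G$ and a real function $V$, both smooth, such that $S=-\dv(G\nabla)+V$ satisfies
$$
S\chi=\phi,\qquad\int_\T Gj\,dy=q .
$$
\end{lemma}

\begin{proof}
We begin near a point of $\Sigma$, where we have to prescribe the real functions $Su$ and $Sw$. No sign
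condition is imposed on $G$. The class of operators $S$ is preserved by $S\mapsto\rho S\rho$ for a real
nonvanishing function $\rho$. Up to multiplication by the Jacobian, it is also preserved by changes of
coordinates.

In case (a) we use $y_1=u$ and $y_2=w$ as coordinates and take $V=0$ and $G$ diagonal. Then
$Su=-\partial_1G_{11}$ and $Sw=-\partial_2G_{22}$, and we only need to integrate.

In case (b) these transformations allow us to assume that either $u=1$ or $u=y_1$. The Hessian of $w$ still
has negative determinant. First we prescribe $Su$, by the choice of $V$ if $u=1$ and by the choice of
$G_{11}$ if $u=y_1$. Then we add to $G$ the stress tensor of an Airy function $s$,
$$
\begin{pmatrix}s_{22}&-s_{12}\\-s_{12}&s_{11}\end{pmatrix},
$$
where subscripts on $s$ and $w$ denote derivatives. Its columns have no divergence. Hence $Su$ is unchanged,
while $Sw$ changes by
$$
-\big(w_{22}s_{11}-2w_{12}s_{12}+w_{11}s_{22}\big).
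$$
This is a strictly hyperbolic linear operator applied to $s$. Solving a noncharacteristic Cauchy problem,
we can give it any smooth value near the point, with smooth dependence on $z$.

Cut off the coefficients of these local solutions and call the sum $S'$, with matrix $G'$. The remainder
$\phi'=\phi-S'\chi$ vanishes near $\Sigma$, and $\int\bar\chi\phi'$ is real. Lemma~\ref{lem:div} gives a
real field $Y$, vanishing near $\Sigma$, with
$$
\dv Y=-\im(\bar\chi\phi'),\qquad\int_\T Y\,dy=q-\int_\T G'j\,dy .
$$
Set
$$
G''=\frac{Yj^\top+jY^\top}{|j|^2}-\frac{(Y\cdot j)\,jj^\top}{|j|^4},\qquad
V''=\frac{\phi'+\dv(G''\nabla\chi)}{\chi}.
$$
Both are smooth, since their numerators vanish near the zeros of $j$, which include those of $\chi$.
We have $G''j=Y$, and hence $|\chi|^2\im V''=\im(\bar\chi\phi')+\dv Y=0$. Therefore
$S=S'-\dv(G''\nabla)+V''$ has the required properties.
\end{proof}

\section{Appendix: Two periodic operators in the plane}\label{sec:per}

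It remains to provide the operator $A$ and the weight $b$. For the facts on Hill's equation used below
we refer to \cite{ea}.

\begin{lemma}\label{lem:lame}
There is an operator $A$ for which $0$ is an ample edge.
\end{lemma}

\begin{proof}
Consider the Lam\'e potential $v(t)=12m\sn^2(t|m)$ with period $2K$. The operator $-d^2/dt^2+v$ has
exactly three open gaps. Its five lowest band edges $e_0<e_0'<e_1<e_1'<e_2$ are (see \cite[Ch.~IX]{ar})
\begin{gather*}
e_0,\,e_2=2+5m\mp2\sqrt{1-m+4m^2},\qquad e_0'=5+2m-2\sqrt{4-m+m^2},\\
e_1=5+5m-2\sqrt{4-7m+4m^2},\qquad e_1'=4+4m .
\end{gather*}
The eigenfunctions $u_0>0$ and $u_2$ for $e_0$ and $e_2$ have the form $\dn\cdot(\sn^2-\mathrm{const})$, up to
a constant factor. The eigenfunction $u_1$ for $e_1$ has the form $\sn\cdot(\sn^2-\mathrm{const})$. It is
antiperiodic and has one zero per period.

Take $m=(7-\sqrt{21})/8$. Then $4-7m+4m^2=9/4$, so $e_1=2+5m$. The five edges are approximately $1.449$,
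$1.711$, $3.511$, $5.209$, $5.573$, and
\be\label{eq:edges}
e_0'+e_1'<2e_1=e_0+e_2 .
\ee

Put $p=u_1/u_0$ and $P=u_2/u_0$. Each quotient $f=u_l/u_0$, $l=1,2$, solves
\be\label{eq:quot}
(u_0^2f')'=-(e_l-e_0)u_0^2f,
\ee
so the zeros of $f$ and of $f'$ are simple. We want to arrange that
\be\label{eq:sep}
\text{none of the pairs } (p,P),\ (p,P'),\ (p',P') \text{ has a common zero.}
\ee
The zeros of $p$ form the set $2K\Z$. Those of $P'$ form $K\Z$, since $P$ is a nonconstant M\"obius
function of $\sn^2$. So, modulo $2K$, the only violations of \eqref{eq:sep} are $p(0)=P'(0)=0$ and
$p'(K)=P'(K)=0$.

To remove them, let $v$ evolve for a short time under the Korteweg--de Vries flow $\dot v=6vv'-v'''$. It
remains real analytic and $2K$-periodic with the same band edges, and the eigenfunctions obey
$\dot u_l=(2v+4e_l)u_l'-v'u_l$ (see \cite[Ch.~1]{gh}). For $f=u_l/u_0$ this gives
$$
\dot f=(2v+4e_l)f'+4(e_l-e_0)f\,u_0'/u_0 .
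$$
Thus a zero of $f$ moves with velocity $-2v-4e_l$. Differentiating and using \eqref{eq:quot}, we find that
a zero of $f'$ at which also $u_0'=0$ has velocity $2v-4(e_l+e_0)$. Initially $v(0)=u_0'(0)=u_0'(K)=0$.
Hence the zeros of $p$ and $P'$ leave $0$ with velocities $-4e_1$ and $-8e_1$. Those of $p'$ and $P'$
leave $K$ with velocities differing by $4(e_2-e_1)$. So \eqref{eq:sep} holds for small positive times,
and we fix one of them.

Now let $U(y)=v(y_1)+v(y_2)-2e_1$, with lattice $(4K\Z)^2$. Number the bands of the Hill operator from $0$.
By \eqref{eq:edges}, the sum of its $l$-th and $l'$-th bands lies strictly below $2e_1$ if $l+l'\le1$. It
has minimum $2e_1$ if $l+l'=2$, and it lies strictly above $2e_1$ otherwise. The edges $e_0,e_1,e_2$ are
nondegenerate, and their eigenfunctions are $4K$-periodic. This proves (i). After division by
$u_0(y_1)u_0(y_2)$, which does not affect (ii)--(iv), a basis of $\cE$ is
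$$
\varphi_1=P(y_1),\qquad\varphi_2=P(y_2),\qquad\varphi_3=p(y_1)p(y_2).
$$

(ii). The nonzero vectors $J\varphi_1$, $J\varphi_2$ are independent unless $P'(y_1)=P'(y_2)=0$. In that
case $p'(y_1)p(y_2)\ne0$ by \eqref{eq:sep}, so $J\varphi_1$, $J\varphi_3$ are independent. Where $P'(y_1)=0$,
the Wronskian equals $\pm P(y_1)p'(y_1)P'(y_2)p(y_2)$, which is not identically zero in $y_2$.

(iii). Suppose $w=\sum\alpha_l\varphi_l$ vanishes at $y$ together with its first and second derivatives.
If $\alpha_3=0$, then $\alpha_1=\alpha_2=0$ because the zeros of $P'$ are simple. If $\alpha_3\ne0$, then
$\partial_1\partial_2w=0$ gives, say, $p'(y_1)=0$. Using \eqref{eq:sep}, we obtain in turn $\alpha_1=0$ from
$\partial_1w=0$, then $p(y_2)=0$ from $\partial_1^2w=0$, and then $\alpha_2=0$ from $w=0$. But now
$\partial_2w=\alpha_3p(y_1)p'(y_2)\ne0$, a contradiction.

(iv). By \eqref{eq:sep}, the vector $(\varphi_1,\varphi_2,\varphi_3)$ never vanishes. On the common zero
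set $Z\subset\R^2$ of two independent elements it is thus a nonzero multiple of a fixed vector $\beta$.
If $Z$ is infinite modulo periods, it contains an arc. If $\beta_3=0$, then $Z$ contains a segment on which,
say, $y_1$ is a fixed zero of $p$. Then $P(y_2)/P(y_1)$ is constant on this segment, which is impossible.

If $\beta_3\ne0$, the component of $Z$ containing the arc is a compact subset of an open rectangle on which
$\varphi_3\ne0$. A compact real analytic curve is a finite graph whose vertices have even degree \cite{su},
so it contains a Jordan curve. An element of $\cE$ vanishing on this curve, divided by the solution
$u_1(y_1)u_1(y_2)$, satisfies the maximum principle in the rectangle. It therefore vanishes inside the
curve, and hence everywhere by analyticity. This is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:b}
Let $0<\mu_0<\mu_1$. There are a smooth $\Z^2$-periodic function $b>0$ and $c>0$ such that the operator
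$-\Delta-\mu b$ in $L^2(\R^2)$ has no spectrum in $(-c,c)$ for any $\mu\in[\mu_0,\mu_1]$.
\end{lemma}

\begin{proof}
Fix a nonzero smooth function $0\le\beta\le1$ supported in the unit disc. On the cell
$[-\frac12,\frac12]^2$ set
$$
b(x)=\eps+\eta\,r^{-2}\beta(x/r),\qquad r<\tfrac12 .
$$
If $f\in H^1$ has mean zero on the disc $|x|<r$, Poincar\'e's inequality gives, on the cell,
$$
\int r^{-2}\beta(x/r)|f|^2\le C\int|\nabla f|^2,\qquad\int|f|^2\le C_r\int|\nabla f|^2,
$$
with $C$ independent of $r$. Choose first $\eta$, then $r$, and then $\eps>0$ such that
$$
C\eta\mu_1=\tfrac14,\qquad\frac{2\pi}{\log(1/(2r))}<\eta\mu_0\int\beta,\qquad C_r\eps\mu_1=\tfrac14 .
$$
By the first and the last condition, the second Neumann eigenvalue of $-\Delta-\mu b$ on the cell is at
least $1/(2C_r)$. Next take the test function which equals $1$ for $|x|\le r$, vanishes for
$|x|\ge\frac12$, and is harmonic in between. By the second condition it shows that the first Dirichlet
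eigenvalue is negative, uniformly in $\mu$. By Dirichlet--Neumann bracketing, the first band lies below
$-c$ and all others lie above $c$.
\end{proof}

\end{document}
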